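\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Pf}{\noindent {\it Proof}}
\newcommand{\ed}{\qed\vspace{3mm}}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\Dsg}{\mathrm D^{\mathrm{gr}}_{\mathrm{sg}}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}

\title{Full exceptional collections on quotients of cones and on weighted flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
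\begin{document}
\maketitle

\section*{Introduction}

A smooth projective variety on which a torus acts with finitely many fixed points is paved by
affine spaces. To our knowledge it is an open problem whether its derived category always has a
full exceptional collection, and the same is true for orbifolds. The answer is positive for toric
orbifolds (see \cite{Kaw}) and for flag varieties (see \cite{SvdK}).

Such spaces come in infinite families. We work over $\C$. By a {\it cone} we mean a normal
affine variety $Y=\Spec R$ with an action of a torus $T$ such that some cocharacter $\xi$ of $T$
defines a nonnegative grading of $R$ with $R_0=\C$. Such a $\xi$ is called a {\it Reeb vector}.
Let $o$ be the vertex of $Y$ and let $Y^\circ=Y\setminus\{o\}$. If $Y^\circ$ is smooth, every
Reeb vector gives a smooth proper Deligne--Mumford stack
$$X_\xi=[Y^\circ/_\xi\,\Gm]$$
with a line bundle $\OO(1)$. For $Y=\mathbb A^n$ these are the weighted projective spaces, and
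for the cone over $G/P$ they are the weighted flag varieties of Corti and Reid \cite{CR}.

When $R$ is Gorenstein there are two finer questions. The first is whether $\Db(X_\xi)$ has a
{\it rectangular Lefschetz decomposition}, that is, a semiorthogonal decomposition of the form
$\lan\BB,\BB(1),\ldots,\BB(a-1)\ran$. Kuznetsov \cite{Kuz} showed that a decomposition of this kind on the base of a
cone leads to a crepant categorical resolution. The second is whether the graded singularity
category $\Dsg(R)$ has a full exceptional collection. Exceptional collections or tilting objects in
graded singularity categories have been constructed, among other cases, for:

\noindent isolated Gorenstein quotient singularities (see \cite{Ueda});

\noindent Gorenstein rings of dimension one (see \cite{BIY});

\noindent a class of invariant rings of a one-dimensional torus (see \cite{CLZ});

\noindent invertible polynomials with their maximal grading (see \cite{FKK}).

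In this paper we prove a converse to Kuznetsov's construction for geometric resolutions.
A crepant resolution $W$ of $Y$ gives a rectangular Lefschetz decomposition of $\Db(X_\xi)$ for
{\it every} Reeb vector $\xi$, and its block is glued from the derived categories of the fixed
components of $\xi$ in $W$ (Theorem \ref{rect-thm}). If the fixed points are isolated, both
$\Db(X_\xi)$ and $\Dsg(R)$ have full exceptional collections (Theorem \ref{sing-thm}). This
applies to the anticanonical cone over any Fano manifold with a $\Gm$-action with finitely many
fixed points (Theorem \ref{fano-thm}).

We also treat cones that need not be Gorenstein or have a crepant resolution. If $Y^\circ$ is
smooth and $T$ has finitely many one-dimensional orbits, then $X_\xi$ has a full exceptional
collection for generic $\xi$. When $T$ has rank two, there are only finitely many exceptions
(Theorem \ref{generic-thm}). The consequences for weighted flag varieties of all types are in
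Theorem \ref{flag-thm}.

All the proofs rest on the window theorem of Halpern-Leistner \cite{HL}. That a wall-crossing
changes the derived category by copies of the fixed locus is due to Halpern-Leistner and to Ballard,
Favero and Katzarkov \cite{BFK}, following Kawamata's toric argument \cite{Kaw}. The relation between
shifting a window and mutation is studied in \cite{HLS}. What we add is that all the walls can be
crossed at once, with their contributions interleaved in any order, and a Diophantine choice of
the one-parameter subgroup that puts every wall in the favourable direction.

These results fall short of solving the problem stated at the beginning. A given projective
manifold is one member of the family attached to its cone, and it is usually one of the members
that our theorems leave out. The remark at the end of Section \ref{generic-sec} explains why.

\section{Windows for a pair of opposite stratifications}

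Let a torus $H$ act on a smooth quasi-projective variety $U$, and put $\DD=\Db([U/H])$.
A function $f$ has weight $m$ if $f(hx)=m(h)f(x)$. Equivariant sheaves are graded accordingly,
so the weights of the cotangent space at a fixed point are the weights of local coordinates.

Let $\la_1,\ldots,\la_r$ be cocharacters of $H$ and let $Z_i$ be a connected component of the
fixed locus of $\la_i$. Set
$$S_i^+=\{x\ |\ \lim_{t\to0}\la_i(t)x\in Z_i\},\qquad
S_i^-=\{x\ |\ \lim_{t\to\infty}\la_i(t)x\in Z_i\}.$$
By the theorem of Bia\l ynicki-Birula \cite{BB} these are affine bundles over $Z_i$.
Let $p_i$ be the sum of the positive $\la_i$-weights of $\Omega_U|_{Z_i}$ and let $-n_i$ be the sum of
the negative ones. Thus $p_i$ and $-n_i$ are the weights of the determinants of the conormal
bundles of $S_i^-$ and $S_i^+$, and
$$\ka_i=p_i-n_i$$
is the weight of the canonical bundle $K_U$ along $Z_i$.
For $E\in\DD$ we denote by $\wt_iE$ the set of $\la_i$-weights of the cohomology sheaves of the
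derived restriction $E|_{Z_i}$. An inequality involving $\wt_iE$ is meant to hold for every element
of this set. We write $\Db([Z_i/H])_v$ for the subcategory of objects of pure $\la_i$-weight $v$.

We say that the sets $S_i^-$ form a {\it stratification} if they are pairwise disjoint and can be
ordered so that the union of every initial segment is closed. They need not cover $U$, and we denote their complement by
$U^-$. This is a KN stratification in the sense of \cite{HL}. We use the same term for the
sets $S_i^+$.

\begin{thm}\label{HL-thm} (Theorem 2.10, Lemma 2.9 and Amplification 2.11 of \cite{HL})
Assume that the $S_i^-$ form a stratification, and let $v\in\Z^r$.

\noindent (i) Restriction to $U^-$ is an equivalence from the subcategory
$\{E\ |\ v_i\le\wt_iE<v_i+p_i \text{ for all }i\}$ onto $\Db([U^-/H])$.

\noindent (ii) If $U^-$ is empty, there is a semiorthogonal decomposition
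$$\DD=\big\lan\,\{E\ |\ \wt_iE<v_i+p_i\text{ for all }i\},\ \{E\ |\ \wt_iE\ge v_i\text{ for all }i\}\,\big\ran.$$

\noindent (iii) If $r=1$, then pullback to $S_1^-$ followed by pushforward to $U$ is an equivalence
from $\Db([Z_1/H])_{v_1}$ onto the subcategory of objects supported on $S_1^-$ with
$v_1\le\wt_1E\le v_1+p_1$.
\end{thm}

For the rest of this section we assume:

\vspace{1mm}
\noindent $(*)$ {\it the sets $S_i^-$ form a stratification, and the sets $S_i^+$ form a
stratification that covers $U$.}
\vspace{1mm}

\noindent For $w\in\Z^r$ put
$$\DD^{\le w}=\{E\ |\ \wt_iE\le w_i\text{ for all }i\},\qquad
\DD^{>w}=\{E\ |\ \wt_iE>w_i-n_i\text{ for all }i\}.$$
Theorem \ref{HL-thm}(ii), applied to the cocharacters $-\la_i$ and to $v=-w$, gives
\begin{equation}\label{cut-eq}
\DD=\lan\DD^{>w},\DD^{\le w}\ran.
\end{equation}
We order $\Z^r$ coordinatewise and denote its standard basis by $e_1,\ldots,e_r$. For $w\le w'$ let
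$$\CC(w,w']=\DD^{>w}\cap\DD^{\le w'}=\{E\ |\ w_i-n_i<\wt_iE\le w'_i\text{ for all }i\}.$$

\begin{lem}\label{slide-lem}
(i) For $w\le w'\le w''$ one has $\CC(w,w'']=\lan\,\CC(w',w''],\ \CC(w,w']\,\ran$.

\noindent (ii) The category $\CC(w,w+e_i]$ is equivalent to $\Db([Z_i/H])_{w_i+1}$.

\noindent (iii) If $\ka=(\ka_1,\ldots,\ka_r)\ge0$, then restriction is an equivalence from
$\CC(w,w+\ka]$ onto $\Db([U^-/H])$.
\end{lem}

\Pf . (i) Both categories on the right lie in $\CC(w,w'']$, and they are semiorthogonal by
\eqref{cut-eq}. Given $E\in\CC(w,w'']$, take the triangle $E'\to E\to E''$ with
$E'\in\DD^{\le w'}$ and $E''\in\DD^{>w'}$. Since $E$ and $E'$ lie in $\DD^{\le w''}$, so does $E''$.
Since $E$ and $E''$ lie in $\DD^{>w}$, so does $E'$.

\noindent (ii) Order the strata $S_j^+$ as in the definition of a stratification, and let $U_i$ be
the complement of those preceding $S_i^+$. For $j\ne i$ the condition on $\wt_jE$ confines it to $n_j$
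consecutive integers. This is the condition of Theorem \ref{HL-thm}(i) for the cocharacter $-\la_j$.
Applying that theorem to the preceding strata, we see that restriction identifies $\CC(w,w+e_i]$ with
the subcategory of $\Db([U_i/H])$ defined by the conditions at $Z_i$ and at the later $Z_j$.

The later strata cover $U_i\setminus S_i^+$. So, by Theorem \ref{HL-thm}(i) again, the conditions at the
later $Z_j$ say exactly that $E$ vanishes on $U_i\setminus S_i^+$. We are left with the objects
on $U_i$ that are supported on the closed subset $S_i^+$ and satisfy
$w_i+1-n_i\le\wt_iE\le w_i+1$. Now apply Theorem \ref{HL-thm}(iii) to $-\la_i$.

\noindent (iii) Put $v_i=w_i-n_i+1$. Then $v_i+p_i-1=w_i+\ka_i$, so $\CC(w,w+\ka]$ is the
subcategory of Theorem \ref{HL-thm}(i).
\ed

Joining $w$ to $w+\ka$ by a lattice path with steps $e_i$, we obtain the following statement.

\begin{lem}\label{path-lem}
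Assume $(*)$ and $\ka\ge0$. Then $\Db([U^-/H])$ has a semiorthogonal decomposition which contains,
for each $i$, exactly $\ka_i$ components of the form $\Db([Z_i/H])_v$, and no others. \ed
\end{lem}

\section{Rectangular decompositions from crepant resolutions}\label{crep-sec}

Fix a cone $Y=\Spec R$ of positive dimension and a Reeb vector $\xi$, through which $\Gm$ acts. Let
$\pi:W\to Y$ be a projective $\Gm$-equivariant resolution of singularities. The components
$F_1,\ldots,F_r$ of the fixed locus of $W$ lie in $\pi^{-1}(o)$, so they are smooth and projective. Put
$$W_\xi=[(W\setminus\pi^{-1}(o))/\Gm].$$
If $\pi$ is an isomorphism over $Y^\circ$ then $W_\xi=X_\xi$. As usual, $\OO(1)$ corresponds to the
graded module $R(1)$, so tensoring with it lowers all weights by one.

\begin{lem}\label{W-lem}
The data $U=W$, $H=\Gm$, $\la_i=\mathrm{id}$, $Z_i=F_i$ satisfy $(*)$, and $U^-=W\setminus\pi^{-1}(o)$.
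There is exactly one index $i$ with $n_i=0$, and for this index $\ka_i>0$.
\end{lem}

\Pf . Choose an equivariant closed embedding $W\subset Y\times\mathbb P^N$, where $\Gm$ acts
diagonally on the homogeneous coordinates. For $x\in W$ let $c^+(x)$ and $c^-(x)$ be the smallest
and the largest weight of a homogeneous coordinate that does not vanish at $x$.

The limit of $tx$ as $t\to0$ always exists. It is obtained by replacing $\pi(x)$ with $o$ and keeping
only the coordinates of weight $c^+(x)$. So the $S_i^+$ cover $W$. The sets $\{c^+\ge c\}$ are closed. On
$\{c^+=c\}$ the limit map is a morphism, so this set is a disjoint union of relatively closed sets $S_i^+$.
Hence the $S_i^+$ form a stratification.

The limit as $t\to\infty$ exists if and only if $\pi(x)=o$. The same argument, with the closed
sets $\{c^-\le c\}\cap\pi^{-1}(o)$, applies to the $S_i^-$.

Finally, $n_i=0$ means that $S_i^+$ is open, which happens for exactly one $i$ because $W$ is
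irreducible. For this $i$ we have $p_i>0$, since the action is nontrivial.
\ed

We number the components so that $n_1=0$. If $R$ is Gorenstein, its canonical module is $R(-a)$
for an integer $a$, the {\it Gorenstein parameter} of the grading $\xi$. The resolution is
{\it crepant} if $K_W\simeq\pi^*K_Y$. A crepant resolution is an isomorphism over the smooth locus of $Y$.

\begin{thm}\label{rect-thm}
Assume that $R$ is Gorenstein and $\pi$ is crepant. Then $a>0$ and there is a semiorthogonal
decomposition
$$\Db(W_\xi)=\lan\BB,\BB(1),\ldots,\BB(a-1)\ran,\qquad \BB=\lan\BB_1,\ldots,\BB_r\ran,$$
where $\BB_i\simeq\Db(F_i)$ and $\OO\in\BB_1$.
\end{thm}

\Pf . We have $K_W\simeq\OO(-a)$, so $\ka_i=a$ for all $i$. Hence $a>0$ by Lemma \ref{W-lem}.
Write $\mathbf 1=(1,\ldots,1)$. By Lemma \ref{slide-lem}(iii), restriction identifies
$\CC(-a\mathbf 1,0]$ with $\Db(W_\xi)$. Put $\BB=\CC(-\mathbf 1,0]$. Directly from the definition,
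$$\CC(-(j+1)\mathbf 1,-j\mathbf 1]=\BB(j).$$
Restriction commutes with the twist by $\OO(1)$, so Lemma \ref{slide-lem}(i) gives the first decomposition.

Next, put
$$\BB_i=\CC(-e_1-\ldots-e_i,\ -e_1-\ldots-e_{i-1}].$$
Then $\BB=\lan\BB_1,\ldots,\BB_r\ran$ by Lemma \ref{slide-lem}(i). By Lemma \ref{slide-lem}(ii),
$\BB_i\simeq\Db([F_i/\Gm])_0=\Db(F_i)$. The category $\BB_1$ is defined by the conditions
$-1<\wt_1E\le0$ and $-n_i<\wt_iE\le0$ for $i>1$. The sheaf $\OO$ satisfies them because $n_i>0$
for $i>1$.
\ed

Recall that $\Dsg(R)$ is the quotient of the bounded derived category of finitely generated graded
$R$-modules by the perfect complexes.

\begin{thm}\label{sing-thm}
Let $Y=\Spec R$ be a Gorenstein cone with $Y^\circ$ smooth, and let $W$ be an equivariant
projective crepant resolution of $Y$. Let $\xi$ be a Reeb vector with exactly $r<\infty$ fixed
points in $W$. Then $\Db(X_\xi)$ has a full exceptional collection
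$$(E_1,\ldots,E_r,\ E_1(1),\ldots,E_r(1),\ \ldots,\ E_1(a-1),\ldots,E_r(a-1))$$
with $E_1=\OO$, and $\Dsg(R)$ has a full exceptional collection of length $a(r-1)$.
\end{thm}

\Pf . Each $\BB_i$ is the derived category of a point, so it is generated by one exceptional
object $E_i$. Since $\OO$ is an indecomposable object of $\BB_1$, we may take $E_1=\OO$.
This proves the first claim.

Now move the line bundles $\OO(j)$ to the beginning of the collection, mutating the other objects
through them. We get a full exceptional collection
$$(\OO,\OO(1),\ldots,\OO(a-1),\ E'_1,\ldots,E'_{a(r-1)}).$$
Orlov's theorem (Theorem 2.5 of \cite{Orl}) states that for $a>0$ there is a
semiorthogonal decomposition
$$\Db(X_\xi)=\lan\OO,\ldots,\OO(a-1),\Dsg(R)\ran.$$
Thus the $E'_j$ form a full exceptional collection in $\Dsg(R)$.
\ed

Note that if $T$ acts on $W$ with finitely many fixed points, the hypothesis on $\xi$ only excludes
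the hyperplanes defined by the tangent weights at these points.

Here is the main source of examples. Let $X$ be a smooth projective variety with an action $\eta$ of
$\Gm$ and an equivariant ample line bundle $L$. Let $F_i$ be the fixed components, and let $m_i$ and $k_i$
be the weights of $L$ and of $K_X^{-1}$ along $F_i$. Here $K_X$ has its natural equivariant structure.
Choose an integer $d$ with $d+m_i>0$ for all $i$. Grade the ring $R=\bigoplus_jH^0(X,L^j)$ by
giving a section of $L^j$ of weight $m$ the degree $dj+m$. All weights of $H^0(X,L^j)$ are at least
$j\min m_i$, so this grading is a Reeb vector. We denote the corresponding stack by $X(L,\eta,d)$.

\begin{thm}\label{fano-thm}
(i) If $d+m_i\ge k_i$ for all $i$, then $\Db(X(L,\eta,d))$ has a semiorthogonal decomposition
with $d+m_i-k_i$ copies of $\Db(F_i)$ for each $i$.

\noindent (ii) If $X$ is Fano and $L=K_X^{-1}$, then $\Db(X(L,\eta,d))$ has a rectangular Lefschetz
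decomposition of length $d$, whose block is glued from one copy of each $\Db(F_i)$.

\noindent (iii) If, in addition, $\eta$ has exactly $r<\infty$ fixed points, then
$\Db(X(L,\eta,d))$ and $\Dsg(R)$ have full exceptional collections of lengths $dr$ and $d(r-1)$.
\end{thm}

\Pf . The total space $W$ of $L^{-1}$ is a projective resolution of $\Spec R$, and it is an isomorphism
away from the vertex. Over $F_i$ the fibre coordinate has degree $d+m_i>0$. Hence the fixed components
of $W$ are the $F_i$, lying in the zero section, and $\ka_i=d+m_i-k_i$. Part (i) now follows
from Lemmas \ref{W-lem} and \ref{path-lem}.

For $L=K_X^{-1}$ the ring $R$ is Cohen--Macaulay by Kodaira vanishing. The variety $W$ carries
a nowhere vanishing volume form of degree $d$. So $R$ is Gorenstein with $a=d$, and $W$ is crepant.
Parts (ii) and (iii) follow from Theorems \ref{rect-thm} and \ref{sing-thm}.
\ed

\section{The case of a generic Reeb vector}\label{generic-sec}

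In this section $Y$ is a cone such that $Y^\circ$ is smooth. We assume that the torus $T$ has rank
$\rho\ge2$, acts effectively, and has finitely many one-dimensional orbits $O_1,\ldots,O_r$.
Let $M$ and $N$ be the lattices of characters and cocharacters of $T$, and let $\sigma\subset M_\R$ be the
convex cone spanned by the weights of $R$. It is pointed and has dimension $\rho$. The Reeb vectors
are the elements of $N$ that are positive on $\sigma\setminus\{0\}$.

The weights of the homogeneous functions that do not vanish on $O_i$ lie on one ray. Let
$\mu_i\in\sigma$ be its primitive generator. The subtorus $T_i=\ker\mu_i$ fixes $O_i$ pointwise. Its fixed
locus in $Y^\circ$ is smooth and consists of one-dimensional orbits, so it is a curve. Therefore the
weights of $T_i$ on the conormal bundle of $O_i$ are nonzero. Lift them to characters $\beta_{ij}\in M$,
listed with multiplicities, and put $\beta_i=\sum_j\beta_{ij}$. No $\beta_{ij}$ is proportional to $\mu_i$.

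\begin{lem}\label{plane-lem}
Let $\xi$ be a Reeb vector and let $(\xi,\la)$ be a basis of a saturated sublattice of $N$. Put
$$\nu_i=\lan\xi,\mu_i\ran\la-\lan\la,\mu_i\ran\xi.$$
Assume that for all $i$ and $j$
\begin{equation}\label{nonzero-eq}
\lan\nu_i,\beta_{ij}\ran\ne0,
\end{equation}
\begin{equation}\label{positive-eq}
\lan\xi,\mu_i\ran+\lan\nu_i,\beta_i\ran\ge0.
\end{equation}
Then $\Db(X_\xi)$ has a full exceptional collection.
\end{lem}

\Pf . Let $H\subset T$ be the two-dimensional subtorus spanned by $\xi$ and $\la$. Let $\alpha$ be its
character with $\lan\xi,\alpha\ran=0$ and $\lan\la,\alpha\ran=1$. We take $U=Y^\circ\times\mathbb A^1$,
where the coordinate on $\mathbb A^1$ has weight $\alpha$. We put $Z_i=O_i\times\{0\}$, and we let
$\la_i$ be the primitive cocharacter that is a positive multiple of $\nu_i$. Note that
$\lan\nu_i,\mu_i\ran=0$ and $\lan\nu_i,\alpha\ran=\lan\xi,\mu_i\ran>0$.

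\vspace{1mm}\noindent
{\bf Step 1}. {\it If $\nu$ is a nonzero cocharacter of $H$, every connected component $Z$ of its fixed
locus in $Y^\circ$ is one of the $O_i$, and then $\nu$ is proportional to $\nu_i$.}
Indeed, $Z$ is smooth, closed in $Y^\circ$ and $T$-stable. The torus $T$ has a fixed point on the projective
variety $Z/_\xi\,\Gm$, so $Z$ contains some $O_i$. Then $\lan\nu,\mu_i\ran=0$, so $\nu$ is proportional to
$\nu_i$. By \eqref{nonzero-eq}, $Z$ has dimension one along $O_i$. Since $O_i$ is closed in $Y^\circ$,
we get $Z=O_i$. In particular, $Z_i$ is a component of the fixed locus of $\la_i$ in $U$.

\vspace{1mm}\noindent
{\bf Step 2}. {\it Condition $(*)$ holds, and $U^-=Y^\circ\times\Gm$.}
Choose homogeneous generators of $R$ of positive degree. Define the slope of a weight
$m\in\sigma\setminus\{0\}$ to be $\lan\la,m\ran/\lan\xi,m\ran$. The sign of $\lan\nu_i,m\ran$ is the sign of the
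difference between the slopes of $m$ and $\mu_i$.

For $y\in Y^\circ$ let $s^+(y)$ and $s^-(y)$ be the smallest and the largest slope of a generator that does
not vanish at $y$. Let $\nu$ be a positive multiple of $\la-s^+(y)\xi$ that lies in $N$.
Then $\nu(t)y$ has a limit in $Y^\circ$ as $t\to0$, obtained by keeping only the coordinates of slope
$s^+(y)$. By Step 1 this limit lies in some $O_i$, and $\mu_i$ has slope $s^+(y)$. Conversely, if
$\la_i(t)y$ tends to a point of $O_i$, then the slope of $\mu_i$ is $s^+(y)$.

So the attracting sets of the $O_i$ are disjoint and cover $Y^\circ$. The sets $\{s^+\ge s\}$ are closed, and
the limit map is a morphism on $\{s^+=s\}$. Hence the attracting sets form a stratification. In the same way, using $s^-$,
the repelling sets form a stratification that covers $Y^\circ$.

Since $\lan\la_i,\alpha\ran>0$, the set $S_i^+$ is the product of the attracting set of $O_i$ with
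$\mathbb A^1$, and $S_i^-$ is the product of the repelling set with $\{0\}$. This proves the claim.

\vspace{1mm}\noindent
{\bf Step 3}. The kernel of $\alpha$ is $\xi(\Gm)$, so $[U^-/H]=X_\xi$. The weight $\ka_i$ is a positive
multiple of the left-hand side of \eqref{positive-eq}, so Lemma \ref{path-lem} applies.
The torus $H$ acts transitively on $Z_i$, and the stabilizer is the product of $\la_i(\Gm)$ with a finite
abelian group. Hence each category $\Db([Z_i/H])_v$ is generated by finitely many mutually orthogonal
exceptional objects.
\ed

\begin{thm}\label{generic-thm}
(i) If $\rho=2$, then $\Db(X_\xi)$ has a full exceptional collection for all but finitely many
primitive Reeb vectors $\xi$.

\noindent (ii) Let $\rho$ be arbitrary, and let $\Omega\subset N_\R$ be a closed cone whose nonzero
elements are positive on $\sigma\setminus\{0\}$. There is a finite set $\Phi\subset M\setminus\{0\}$ such that
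$\Db(X_\xi)$ has a full exceptional collection for every primitive $\xi\in\Omega\cap N$ with
$\lan\xi,m\ran\ne0$ for all $m\in\Phi$.
\end{thm}

\Pf . (i) Complete $\xi$ to a basis $(\xi,\la)$ of $N$. The vector $\nu_i$ is the contraction of
$\xi\wedge\la$ with $\mu_i$. So it depends only on the orientation of the basis, and it changes sign when the
orientation is reversed. Condition \eqref{nonzero-eq} holds because $\beta_{ij}$ is not proportional to $\mu_i$.
The number $K=\max_i|\lan\nu_i,\beta_i\ran|$ does not depend on $\xi$.

If $\mu_i$ lies in the interior of $\sigma$, only finitely many Reeb vectors satisfy
$\lan\xi,\mu_i\ran<K$. Likewise, only finitely many take values less than $K$ on the primitive generators of both boundary rays of
$\sigma$. So, after discarding finitely many $\xi$, inequality \eqref{positive-eq} holds for both
orientations and for all $i$, except possibly for those $i$ for which $\mu_i$ lies on one particular boundary ray.

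Choose the orientation so that for these $i$ the vector $\nu_i$ is nonnegative on $\sigma$. Then all functions
on $Y$ have nonnegative $\nu_i$-weights, and so does the conormal bundle of $O_i$. Thus
$\lan\nu_i,\beta_i\ran\ge0$, and \eqref{positive-eq} holds for these $i$ as well. Now apply Lemma \ref{plane-lem}.

\noindent (ii) Fix a Euclidean norm on $N_\R$ and the dual norm on $M_\R$. There is $c>0$ such that
$\lan\xi,\mu_i\ran\ge c|\xi|$ for all $\xi\in\Omega$ and all $i$. Choose $\delta>0$ with
$2\delta|\mu_i||\beta_i|\le c$ for all $i$. Let $J$ be the number of pairs $(i,j)$, and put
$$C=\sum_{l=0}^{\rho-2}(J\rho+1)^l,\qquad \Phi=\{m\in M\ |\ 0<|m|\le\rho C/\delta\}.$$

Let $\xi$ be as in the statement, and let $\Lambda\simeq N/\Z\xi$ be the orthogonal projection of $N$ to the
orthogonal complement of $\xi$. The dual lattice of $\Lambda$ is $\{m\in M\ |\ \lan\xi,m\ran=0\}$. By
assumption, all its nonzero vectors are longer than $\rho C/\delta$.
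The transference theorem (Theorem 2.1 of \cite{Ban}) states that the last successive minimum of a lattice,
multiplied by the first minimum of its dual, is at most the rank. Hence $\Lambda$ contains linearly
independent vectors $b_0,\ldots,b_{\rho-2}$ of length at most $\delta/C$.

The characters
$$\gamma_{ij}=\lan\xi,\mu_i\ran\beta_{ij}-\lan\xi,\beta_{ij}\ran\mu_i$$
are nonzero and vanish on $\xi$, so they are nonzero linear forms on $\Lambda$. The value of each of them on
$\sum_lt^lb_l$ is a nonzero polynomial in $t$ of degree at most $\rho-2$. So there is an integer
$t\in[1,J\rho+1]$ at which none of these polynomials vanishes. Dividing the resulting vector by a positive integer, we get a
primitive $\eps\in\Lambda$ with $|\eps|\le\delta$ and $\lan\eps,\gamma_{ij}\ran\ne0$ for all $i,j$.

Lift $\eps$ to $\la\in N$. Then $(\xi,\la)$ is a basis of a saturated sublattice, and
$$\nu_i=\lan\xi,\mu_i\ran\eps-\lan\eps,\mu_i\ran\xi.$$
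Thus $\lan\nu_i,\beta_{ij}\ran=\lan\eps,\gamma_{ij}\ran\ne0$, which is \eqref{nonzero-eq}. Also,
$$|\lan\nu_i,\beta_i\ran|\le2\delta|\xi||\mu_i||\beta_i|\le c|\xi|\le\lan\xi,\mu_i\ran,$$
which gives \eqref{positive-eq}. It remains to apply Lemma \ref{plane-lem}.
\ed

\noindent{\it Remark}. Let $Y$ be the cone over a projective manifold $X$ with a $\Gm$-action, and
let $\xi$ be the standard grading, so that $X_\xi=X$. Then $\lan\xi,\mu_i\ran=1$, and \eqref{positive-eq}
requires all weights of $K_X$ at the fixed points to be at least $-1$. This already fails for every nontrivial action on
$\mathbb P^2$ with isolated fixed points. So Lemma \ref{plane-lem} does not reach $X$ itself, and the
exceptions in Theorem \ref{generic-thm} would need a different argument.

\section{The case of weighted flag varieties}

Let $G$ be a simply connected semisimple group with maximal torus $T_G$. Let $X=G/P$ have positive dimension, and let $L$ be an
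ample line bundle on $X$. For a cocharacter $\eta$ of $T_G$ and an integer $d$ as in Section \ref{crep-sec}, the
stack $X(L,\eta,d)$ is a weighted flag variety in the sense of \cite{CR}. We denote by $e$ the
number of $T_G$-fixed points of $X$. For such a point $x$, let $m_x$ and $k_x$ be the $\eta$-weights of $L$ and $K_X^{-1}$ at $x$.

\begin{thm}\label{flag-thm}
(i) If $L=K_X^{-1}$, then for all $\eta$ and $d$ the category $\Db(X(L,\eta,d))$ has a full
exceptional collection consisting of a block of $e$ objects and its twists by
$\OO(1),\ldots,\OO(d-1)$. If $\eta$ is regular, the graded singularity category of the cone has a full
exceptional collection of length $d(e-1)$.

\noindent (ii) Suppose that $K_X^{-1}=L^s$, that $\eta$ is divisible by $s$ and that $d$ is prime to $s$. Then
$\Db(X(L,\eta,d))$ has a full exceptional collection consisting of a block of $e$ objects and its twists by
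$\OO(s),\OO(2s),\ldots,\OO((d-1)s)$.

\noindent (iii) For any $L$, the category $\Db(X(L,\eta,d))$ has a full exceptional collection whenever
$d+m_x\ge k_x$ for all $x$. It also has one whenever $(\eta,d)$ is generic in the sense of
Theorem \ref{generic-thm}.
\end{thm}

\Pf . Every component of the fixed locus of $\eta$ in $X$ is a flag variety of the centralizer of $\eta$.
Samokhin and van der Kallen \cite{SvdK} proved that every flag variety has a full exceptional collection.
Its length is the number of torus-fixed points, so the lengths for all the components add up to $e$.
Thus (i) follows from Theorem \ref{fano-thm}(ii),(iii), and the first claim of (iii) follows from
Theorem \ref{fano-thm}(i).

The one-dimensional orbits of $T_G\times\Gm$ in the cone lie over the $e$ fixed points of $X$. So
Theorem \ref{generic-thm} applies to the quotient of this torus that acts effectively. This is the second
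claim of (iii).

For (ii), write $\eta=s\eta'$. The group of $s$th roots of unity in $\Gm$ acts trivially on $X$. Because $d$ is prime to $s$, it acts
faithfully on the fibres of $L^{-1}$. So it acts freely on $Y^\circ$, and the
quotient is the punctured cone of $L^s=K_X^{-1}$. A section of $L^{sj}$ of $\eta'$-weight $m$ has degree
$s(dj+m)$. Therefore
$$X(L,\eta,d)\simeq X(K_X^{-1},\eta',d),$$
and $\OO(s)$ on the left corresponds to $\OO(1)$ on the right. Now apply (i).
\ed

For example, let $X$ be the Lagrangian Grassmannian $LG(n,2n)$, for which $s=n+1$ and $e=2^n$.
Choose integers $c_1,\ldots,c_n$ and an integer $d>(n+1)\sum|c_i|$ prime to $n+1$. Consider the grading in which
the extremal Pl\"ucker coordinates have degrees $d+(n+1)(\pm c_1\pm\ldots\pm c_n)$. By
Theorem \ref{flag-thm}(ii), the resulting weighted Lagrangian Grassmannian has a full rectangular
Lefschetz collection with $d$ blocks of $2^n$ objects.

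\end{document}
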